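# UNRECOGNISABLE HAKEN 4-MANIFOLDS

Claude

*Autonomous unpublished manuscript*

> ABSTRACT. Hierarchies solve the homeomorphism problem for Haken 3-manifolds, and they solve the word problem for Haken manifolds of any dimension. We show that the homeomorphism problem for closed Haken $n$-manifolds is unsolvable for every $n\ge 4$. In particular it is unsolvable for closed aspherical 4-manifolds. We construct one closed Haken 4-manifold and a computable family of others, each of which is either diffeomorphic to it or has a fundamental group that is not even quasi-isometric to its own. No algorithm tells the two cases apart. Homeomorphism is also undecidable for surface bundles over surfaces, already with fibre of genus two, and already with base of genus three.

## 1. INTRODUCTION

It follows from the work of Haken, Waldhausen, Hemion and Matveev (see [19]) that hierarchies can be used to decide whether two Haken 3-manifolds are homeomorphic. Foozwell and Rubinstein [11] extended the notion of a hierarchy to all dimensions. Their Haken $n$-manifolds are aspherical, and Foozwell [10] proved that their fundamental groups have solvable word problem. We ask whether the classification algorithm extends as well.

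**Definition.** Let $\mathcal C$ be a class of closed manifolds. A manifold $M$ is *recognisable in* $\mathcal C$ if there is an algorithm which takes a triangulation of a member of $\mathcal C$ and decides whether that member is homeomorphic to $M$.

Every closed orientable 3-manifold is recognisable among all such manifolds [17]. Markov [18] found a 4-manifold that is not recognisable among all 4-manifolds. His argument and its refinements [12, 27] rely on $S^2\times S^2$ summands, so they say nothing about aspherical manifolds. Our aim is to prove the following.

**Theorem 1.1.** *For every $n\ge4$ there is a closed orientable Haken $n$-manifold that is not recognisable among closed Haken $n$-manifolds. For $n=4$, homeomorphism may be replaced here by any equivalence relation that is implied by diffeomorphism and implies quasi-isometry of the fundamental groups.*

The homeomorphism statement holds for a very simple 4-manifold. It is a bundle with fibre of genus two over a surface of large genus. Four of the standard generators of the base group, one from each of four handles, act by squares of Dehn twists, and all the others act trivially.

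The closest earlier work is Miller's proof [21] that the isomorphism problem for free-by-free groups is unsolvable. He applies Nielsen moves to generators of Mihailova's subgroups [20] of a product of two free groups, and we use the same device. Zimmermann [28] applied it to higher-dimensional Seifert fibre spaces. There the product of free groups lies in $GL_4(\mathbb Z)$, which calls for manifolds of dimension at least six. Bridson [4] used related ideas for combable groups. We know of no earlier result of this kind for closed aspherical manifolds of dimension four or five.

The proof makes the monodromy of a surface bundle depend on a group presentation. If the presented group is trivial, handle slides in the base make the bundle standard. If it is not, the monodromy group is not finitely presented. The remaining work is to recover that property from the manifold. To recover it from the large-scale geometry alone, we insert the bundle into a hyperbolic 4-manifold, where it becomes a canonical piece.

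Section 2 describes the hierarchies and shows how the monodromy is detected. Section 3 states the main theorem, a version for surface bundles, and two corollaries. In section 4 we construct the monodromy groups, and section 5 contains the proofs.

## 2. HIERARCHIES AND FIBRE SUMS

Throughout, $S$ is a closed orientable surface of genus at least two, with base point $*$, and $\Pi=\pi_1(S,*)$. The mapping class groups $\mathrm{Mod}(S,*)$ and $\mathrm{Mod}(S)$ are regarded as subgroups of $\mathrm{Aut}(\Pi)$ and $\mathrm{Out}(\Pi)$. A *surface group* is the fundamental group of such a surface. We use these standard facts.

- A non-trivial finitely generated normal subgroup of a surface group has finite index.
- Two non-trivial normal subgroups of a surface group never commute.
- Roots in a surface group are unique.
- The conjugacy class of a filling closed curve has finite stabiliser in $\mathrm{Out}(\Pi)$.

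### 2.1. HAKEN MANIFOLDS

We recall the terminology of [11]; see also [7]. A *boundary pattern* divides the boundary of a compact manifold into facets, which meet as they do in a manifold with corners. The pattern is *useful* if each null-homotopic loop that lies in one facet, or consists of one arc in each of two or three facets, bounds a disc in the boundary made of one sector from each of these facets.

Cutting along a two-sided hypersurface transverse to the pattern produces a new pattern. A manifold is *Haken* if it has a *hierarchy*. This is a finite sequence of cuts along $\pi_1$-injective hypersurfaces, themselves Haken, which keeps the pattern useful and ends with cells.

Call a manifold with pattern *right-angled* if the universal cover of each component is homeomorphic, facets to facets, to a product of convex right-angled hyperbolic polyhedra, intervals and lines. The polyhedra need not be compact. In such a cover the facets and their non-empty intersections are contractible, and three facets that meet in pairs have a common point. Hence the pattern is useful and the facets are $\pi_1$-injective and again right-angled. The cuts below pass only through right-angled manifolds, and they induce cuts of the same kind on the hypersurfaces.

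**Lemma 2.1.** *An $S$-bundle over a compact orientable surface of negative Euler characteristic is Haken, with its boundary components as facets. So is the product of a closed such bundle with a torus.*

**Proof.** Give the base a hyperbolic metric with geodesic boundary. Cut it into pairs of pants, and then along seams into right-angled hexagons. Cut the bundle along the preimages of these curves and arcs. At each stage the universal cover is the product of a right-angled convex subset of $\mathbb H^2$ with a plane.

We arrive at copies of $S\times(\text{hexagon})$. Cutting $S$ in the same way leaves products of two hexagons. A torus factor is cut into a cube, one coordinate at a time. $\square$

Let $\Delta$ be the group generated by the reflections in the facets of the right-angled 120-cell in $\mathbb H^4$. Its commutator subgroup $\Delta'$ is torsion-free, preserves orientation and has finite index.

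**Lemma 2.2.** *There is a closed hyperbolic 3-manifold that fibres over the circle, with fibre $S$ and monodromy $\varphi$ say, and has the following property. For every $e\geq1$ the mapping torus $Y$ of $\varphi^e$ embeds as a two-sided totally geodesic hypersurface in a closed orientable hyperbolic 4-manifold $X$, and $X$ cut along $Y$ is Haken.*

**Proof.** Let $s$ be a generating reflection, with mirror $H$. The stabiliser of $H$ is $\langle s\rangle\times\Delta_s$, where $\Delta_s$ is generated by the reflections in the twelve adjacent facets. Killing all other generators defines a retraction $r:\Delta\to\Delta_s$. The stabiliser of $H$ in $\Delta'$ is the commutator subgroup $\Delta_s'$.

By Agol [1], manifolds covering a right-angled reflection 3-orbifold are virtually fibred. So $H/\Delta_s'$ has a finite cover which fibres. This defines $S$ and $\varphi$, and $Y=H/\Omega$ for a finite index subgroup $\Omega$ of $\Delta_s'$. Put
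$$X=\mathbb H^4/(\Delta'\cap r^{-1}(\Omega)).$$
The stabiliser of $H$ in $\pi_1X$ is exactly $\Omega$.

Colour each mirror by the generator to which its reflection is conjugate. Distinct mirrors of one colour are disjoint, and no element of $\Delta'$ exchanges the two sides of a mirror. So each colour projects to an embedded two-sided hypersurface in $X$, and $Y$ is a component of one of them. Cut along $Y$ and then along the remaining mirrors, colour by colour. All the pieces are right-angled, and the last ones are 120-cells. $\square$

### 2.2. FIBRE SUMS AND NIELSEN MOVES

Let $V$ be a handlebody of genus $h$, let $D\subset\partial V$ be a disc, and put $B=\partial V-\mathrm{int}(D)$. A tuple $u=(u_1,\dots,u_h)$ in $\mathrm{Mod}(S,*)$ is the monodromy of an $S$-bundle over $V$, with a section and with a trivialisation over $D$. Let $E^\circ(u)$ be its restriction to $B$. Then $\partial E^\circ(u)=S\times\partial D$ and
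$$\pi_1E^\circ(u)=\Pi\rtimes\pi_1B,$$
where $\pi_1B$ acts through the free group $\pi_1V$.

If $X$ is a closed oriented smooth 4-manifold with a given embedded copy of $S\times D$, we form the *fibre sum*
$$X(u)=\bigl(X-S\times\mathrm{int}(D)\bigr)\cup E^\circ(u).$$
For $X=S\times S^2$ this is an $S$-bundle over a closed surface of genus $h$, which we denote by $E(u)$.

A triangulation of $X(u)$, compatible with the smooth structure, can be computed from words representing the $u_i$. Indeed, $E^\circ(u)$ is obtained from $S\times(\text{planar surface})$ by attaching $h$ pieces. Each piece is the product of a circle with a stack of mapping cylinders, one for each letter of the word. Only finitely many blocks occur, and we triangulate them in advance.

A *Nielsen move* on a tuple permutes its entries, inverts one, or multiplies one by another. Tuples related by such moves are *Nielsen equivalent*.

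**Lemma 2.3.** *Let $u$ and $v$ be $h$-tuples in a subgroup $G$ of $\mathrm{Mod}(S,*)$.*

(a) *If they are Nielsen equivalent, then $X(u)$ and $X(v)$ are diffeomorphic.*

(b) *If their images in every finite quotient of $G$ are Nielsen equivalent, then $\pi_1X(u)$ and $\pi_1X(v)$ have the same finite quotients.*

**Proof.** Every Nielsen move on the basis of $\pi_1V$ is realised by a diffeomorphism of $V$ fixing $D$ pointwise: we exchange two handles, turn one round, or slide one over another. Since $V$ is homotopy equivalent to a graph, a bundle over $V$ trivialised over $D$ is determined by its monodromy. In case (a) we therefore obtain a diffeomorphism $E^\circ(u)\to E^\circ(v)$ which is the identity on the boundary. Extend it by the identity.

For (b), a homomorphism from either group to a finite group kills some characteristic subgroup $\Pi_0$ of finite index in $\Pi$. It is enough to show that the two groups become isomorphic when $\Pi_0$ is killed.

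By van Kampen's theorem, the quotient of $\pi_1X(u)$ is a pushout, over $(\Pi/\Pi_0)\times\pi_1\partial B$, of a group independent of $u$ and the group $(\Pi/\Pi_0)\rtimes\pi_1B$. The latter depends only on the image of $u$ in the finite group $\mathrm{Aut}(\Pi/\Pi_0)$. There the two tuples are Nielsen equivalent. The corresponding diffeomorphism of $V$ gives an isomorphism of the semidirect products which fixes $(\Pi/\Pi_0)\times\pi_1\partial B$. So the pushouts are isomorphic. $\square$

### 2.3. DETECTING THE MONODROMY

The *monodromy group* of an extension of $\Pi$ is the image of the extension in $\mathrm{Out}(\Pi)$. The claim in the next proof is due to Johnson [15]. We include its short proof.

**Lemma 2.4.** *Let $u$ and $v$ be tuples of length at least two whose images in $\mathrm{Mod}(S)$ generate infinite groups. Suppose that $\pi_1E(u)$ and $\pi_1E(v)$ have isomorphic subgroups of finite index. If one of the two monodromy groups is finitely presented, then so is the other.*

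**Proof.** Let $\Gamma=\pi_1E(u)$, and let $C$ be the centraliser of $\Pi$ in $\Gamma$. The monodromy group is $\Gamma/\Pi C$. The group $C$ is infinite, because the meridians of $V$ have trivial monodromy.

Let $\Gamma_0$ have finite index in $\Gamma$, and put $N=\Pi\cap\Gamma_0$ and $C_0=C\cap\Gamma_0$. Both $N$ and $\Gamma_0/N$ are surface groups. By uniqueness of roots, an automorphism of $\Pi$ that fixes $N$ pointwise is trivial. Hence $C_0$ is the centraliser of $N$ in $\Gamma_0$.

The subgroup $NC_0$ has finite index in $\Pi C$. So $\Gamma_0/NC_0$ maps with finite kernel onto a finite index subgroup of the monodromy group. It is therefore infinite, and it is finitely presented exactly when the monodromy group is. It remains to see that $N$ is determined by the abstract group $\Gamma_0$.

**Claim.** *If $N'$ is a normal surface subgroup of $\Gamma_0$ and $\Gamma_0/N'$ is a surface group, then $N'=N$.*

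The image of $N$ in $\Gamma_0/N'$ is finitely generated and normal, so it is trivial or has finite index. If it is trivial, then $N$ has finite index in $N'$. As $\Gamma_0/N$ is torsion-free, $N=N'$.

Suppose the image has finite index. The image of $C_0$ is a normal subgroup commuting with it, so $C_0\subset N'$. Now $C_0$ and $N\cap N'$ are commuting normal subgroups of $N'$, and $C_0\neq1$. Thus $N\cap N'=1$, which gives $N'\subset C_0$. Then $NC_0$ contains the finite index subgroup $NN'$. This contradiction proves the claim and the lemma. $\square$

When the base has boundary we can do better. We need the following case of Theorem 2 of Mosher, Sageev and Whyte [23].

> Let $\Lambda=\Pi\rtimes U$ and $\Lambda'=\Pi\rtimes U'$, where $U$ and $U'$ are non-abelian free groups of finite rank. For every quasi-isometry $q:\Lambda\to\Lambda'$ there is a quasi-isometry $\psi:U\to U'$ such that the Hausdorff distance between $q(f\Pi)$ and $\psi(f)\Pi$ is bounded independently of $f\in U$.

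The comparison of fibres in the next proof follows Farb and Mosher [9].

**Lemma 2.5.** *If two such groups $\Lambda$ and $\Lambda'$ are quasi-isometric, then so are their monodromy groups.*

**Proof.** Let $\rho:U\to\mathrm{Aut}(\Pi)$ and $\rho':U'\to\mathrm{Aut}(\Pi)$ be the two actions. We denote their images in $\mathrm{Out}(\Pi)$ by bars. Fix a word metric on $\Pi$.

For $\alpha\in\mathrm{Aut}(\Pi)$, let $\lambda(\alpha)$ be the infimum of the multiplicative constants of coarsely Lipschitz maps $\Pi\to\Pi$ at finite distance from $\alpha$. Conjugation by an element is at finite distance from left multiplication by it. So $\lambda(\alpha)$ depends only on the outer class of $\alpha$.

The automorphism $\alpha$ increases stable lengths of elements by a factor of at most $\lambda(\alpha)$. Only finitely many conjugacy classes have stable length below a given bound. Applying this to the image of a filling curve, we see that only finitely many outer classes satisfy a given bound on $\lambda$.

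Identify each coset $f\Pi$ with $\Pi$ by left multiplication. The map $q$, followed by a bounded adjustment, gives maps $q_f:\Pi\to\Pi$ from $f\Pi$ to $\psi(f)\Pi$. They are coarse equivalences with control independent of $f$. So they and their coarse inverses are quasi-isometries with a common multiplicative constant $\kappa$.

Take $f_1,f_2\in U$, and put $g=f_2^{-1}f_1$ and $g'=\psi(f_2)^{-1}\psi(f_1)$. Right multiplication by $g^{-1}$ maps $f_1\Pi$ to $f_2\Pi$ and moves every point the same distance. In our coordinates it is $\rho(g)$. The same holds for $g'$ in $\Lambda'$. Therefore $\rho'(g')\circ q_{f_1}$ and $q_{f_2}\circ\rho(g)$ are at finite distance from each other, and
$$\lambda(\rho'(g'))\le\kappa^2\lambda(\rho(g)).$$
It follows that if $\bar\rho(g)$ stays in a finite set, then so does $\bar\rho'(g')$.

Choose a preimage $f\in U$ for each element of $\bar\rho(U)$, and send that element to $\bar\rho'(\psi(f))$. We have just shown that this map is coarsely Lipschitz, and that other choices of preimages change it by a bounded amount. A coarse inverse of $q$ gives a similar map in the opposite direction. The two maps are coarse inverses, since the corresponding maps between $U$ and $U'$ are. $\square$

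## 3. STATEMENT OF THE MAIN THEOREM

In section 4 we fix a finitely presented group $K$ with unsolvable word problem. The letter $w$ will range over the words in its generators. A family of manifolds $M_w$ is *computable* if an algorithm produces a triangulation of $M_w$ from $w$.

**Theorem 3.1.** *There are a closed orientable smooth Haken 4-manifold $M$ and a computable family $M_w$ of such manifolds with the following properties.*

(a) *If $w=1$ in $K$, then $M_w$ is diffeomorphic to $M$.*

(b) *If $w\ne1$ in $K$, then $\pi_1M_w$ is not quasi-isometric to $\pi_1M$.*

(c) *For every $w$, the groups $\pi_1M_w$ and $\pi_1M$ have the same finite quotients.*

The manifolds can be taken to be surface bundles if we weaken (b). Two groups are *commensurable* if they have isomorphic subgroups of finite index.

**Theorem 3.2.** *There are constants $g_0$ and $h_0$ with the following property. Suppose that $g\ge2$ and $h\ge h_0$, or that $g\ge g_0$ is even and $h\ge3$. Then there are $M$ and a computable family $M_w$, all bundles with fibre of genus $g$ over the closed orientable surface of genus $h$, which satisfy* (a), (c) *and*

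(b′) *if $w\ne1$ in $K$, then $\pi_1M_w$ is not commensurable with $\pi_1M$.*

**Corollary 3.3.** *Let $M$ be as in either theorem. No computable function of the numbers of simplices bounds the number of Pachner moves needed to connect two PL triangulations of $M$.*

**Corollary 3.4.** *There is a closed Haken 4-manifold whose fundamental group has unsolvable conjugacy problem.*

We do not know whether theorem 3.2 holds for a base of genus two, or whether there are non-positively curved examples. There are none with word-hyperbolic fundamental groups, because isomorphism of such groups is decidable [26].

## 4. THE MONODROMY GROUPS

Let $F$ be the free group on $x$ and $y$, and put $A=F\times F$. A prime on a group will now denote its commutator subgroup.

### 4.1. A FAMILY OF PRESENTATIONS

We use the form of the Adian–Rabin construction given in Lemma 3.6 of [22]. It takes a finite presentation of a group $J$ and a word $w$, and writes down a finite presentation of a group $L(J,w)$ together with a homomorphism $J\to L(J,w)$. The number of relators does not depend on $w$. The group $L(J,w)$ is generated by two specified words and is normally generated by $w$. If $w\neq1$ in $J$, the homomorphism is injective.

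Let $J$ be the free product of a finitely presented group with unsolvable word problem and Higman's group [14], which is infinite and has no non-trivial finite quotient. Take a non-trivial element $w_0$ of Higman's group and put $K=L(J,w_0)$. Then $K$ contains $J$, so its word problem is unsolvable. Every finite quotient of $K$ kills $w_0$, and is therefore trivial.

**Lemma 4.1.** *There are an integer $m\ge 2$ and an algorithm that produces from $w$ a presentation*
$$Q_w=\langle x,y\mid r_1,\dots,r_m\rangle$$
*with these properties. The group $Q_w$ is trivial if $w=1$ in $K$ and infinite otherwise. It has no non-trivial finite quotient. Modulo $F'$ we have $r_1\equiv x$, $r_2\equiv y$ and $r_j\equiv1$ for $j\ge3$.*

**Proof.** Let $Q_w=L(K,w)$. It is trivial if $w=1$, and contains $K$ otherwise. A finite quotient kills the image of $K$, hence $w$, hence everything.

By enumerating consequences of the relators, we can express the given generators in terms of the two specified ones. Substitution gives a presentation on two generators with two extra relators. Finally, $Q_w$ is perfect, so row operations reduce its matrix of exponent sums to the identity matrix followed by zero rows. We perform these operations as Nielsen moves on the relators. $\square$

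### 4.2. FIBRE PRODUCTS

Put $\ell=m+2$ and consider the following $\ell$-tuples in $A$:
$$t^w=\bigl((x,x),(y,y),(r_1,1),\dots,(r_m,1)\bigr),$$
$$t^*=\bigl((x,x),(y,y),(x,1),(y,1),1,\dots,1\bigr).$$
They agree modulo $A'$, and $t^*$ generates $A$.

Let $R_w\ne1$ be the normal closure of the relators in $F$. The tuple $t^w$ generates Mihailova's group
$$P_w=\{(a,b)\in A: ab^{-1}\in R_w\}.$$
It contains $R_w\times R_w$, and its index in $A$ is the order of $Q_w$. Since $Q_w$ has no non-trivial finite quotient, $R_w$ maps onto every finite quotient of $F$. Hence $P_w$ maps onto every finite quotient of $A$, an observation of Platonov and Tavgen' [25].

We shall use the following theorem of Bridson, Howie, Miller and Short ([5], Theorem D). For two factors it goes back to Grunewald [13].

> Let $L$ be a subgroup of a finite direct product of finitely generated non-abelian free groups. Assume that $L$ projects onto each factor and meets each factor non-trivially. Then $L$ is finitely presented if and only if its projection to each product of two factors has finite index.

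**Definition.** Let $G$ be a group. An $h$-tuple $u^*$ in $G$, together with a computable family of $h$-tuples $u^w$, is a *test family* if the following hold.

(i) If $w=1$, then $u^w$ is Nielsen equivalent to $u^*$.

(ii) The group $\langle u^*\rangle$ is infinite and finitely presented. If $w\ne1$, then $\langle u^w\rangle$ is not finitely presented.

(iii) For every $w$, the images of $u^w$ and $u^*$ in every finite quotient of $G$ are Nielsen equivalent.

Conditions (i) and (iii) will come from a simple observation.

**Lemma 4.2.** *Let $c$, $z$ and $z^*$ be tuples in a group, with $\langle c,z\rangle=\langle c,z^*\rangle$. Extend $(c,z)$ and $(c,z^*)$ by identity entries to a common length of at least $|c|+|z|+|z^*|$. The resulting tuples are Nielsen equivalent.*

**Proof.** Start with $(c,z,1,\dots,1)$. The entries of $z^*$ are words in $c$ and $z$, so Nielsen moves build them in the spare places. The entries of $z$ are words in $c$ and $z^*$, so further moves erase them. $\square$

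**Proposition 4.3.** *For every $h\ge m+4$ there is a test family of $h$-tuples in $A$, with $\langle u^*\rangle=A$ and $\langle u^w\rangle=P_w$.*

**Proof.** Extend $t^*$ and $t^w$ by identity entries. Apply lemma 4.2 with $c=((x,x),(y,y))$, with $z=((r_1,1),\dots,(r_m,1))$ and with $z^*=((x,1),(y,1))$. Its hypothesis holds in $A$ when $w=1$, and it always holds in a finite quotient of $A$. This proves (i) and (iii). If $w\ne1$, then $P_w$ has infinite index in $A$, and the theorem quoted above gives (ii). $\square$

### 4.3. TUPLES OF LENGTH THREE

To shorten the tuples we store all of $t^w$ in one element of a wreath product, in the manner of B. H. and H. Neumann [24]. Fix $k\ge2^{2\ell+1}$ and let
$$G=A^k\rtimes\langle\sigma\rangle,$$
where $\sigma$ has order $k$ and permutes the coordinates cyclically.

**Proposition 4.4.** *For every $h\ge3$ there is a test family of $h$-tuples in $G$.*

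**Proof.** Put $s_a=2^a\in\mathbb Z/k$ for $1\le a\le2\ell$. The differences $s_a-s_b$ with $a\ne b$ are distinct and non-zero. So two different translates of the set $\{s_a\}$ share at most one point.

Let $t=(t_1,\dots,t_\ell)$ be $t^w$ or $t^*$, and let $P$ be the subgroup of $A$ that it generates. Define $z\in A^k$ to have the entry $t_i$ in the two positions $s_i$ and $s_{\ell+i}$, for each $i$, and trivial entries elsewhere. Let $L\subset P^k$ be generated by the $k$ shifts of $z$. It has index $k$ in $\langle\sigma,z\rangle$.

**Claim.** *The group $L$ projects onto $P\times P$ in any two coordinates, and it contains $(P')^k$.*

Fix two coordinates. Each $t_i$ appears in the first coordinate in two different shifts of $z$. At most one of these is non-trivial in the second coordinate. So the projection contains $P\times1$, and likewise $1\times P$.

Now take $i\neq j$ and consider the shifts of $z$ that carry $s_i$ and $s_j$ to $0$. Their supports have no other point in common. Their commutator therefore has entry $[t_i,t_j]$ at $0$ and is trivial elsewhere. The intersection of $L$ with this coordinate factor is normalised by $P$, so it contains $P'$. Shifting proves the claim.

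Write $z^w,L_w$ and $z^*,L_*$ for the objects obtained from $t^w$ and $t^*$. We take
$$u^w=(\sigma,z^w,1,\dots,1),\qquad u^*=(\sigma,z^*,1,\dots,1).$$

The elements $z^w$ and $z^*$ agree modulo $(A')^k$. If $w=1$, then both $L_w$ and $L_*$ contain $(A')^k$ by the claim. So $\langle\sigma,z^w\rangle=\langle\sigma,z^*\rangle$, and lemma 4.2 gives (i).

In a finite quotient of $G$, each coordinate copy of $P_w$ has the same image as the copy of $A$ containing it. The same is then true of their commutator subgroups. Thus the image of $L_w$ contains that of $(A')^k$, and the same argument gives (iii).

Finally, regard $L_w$ and $L_*$ as subgroups of $F^{2k}$. They project onto each factor. They also meet each factor non-trivially, since $P_w'$ contains $R_w'\times R_w'$. By the claim, $L_*$ projects onto every product of two factors, so it is finitely presented. If $w\ne1$, one such projection of $L_w$ is $P_w$, which has infinite index. So $L_w$ is not finitely presented. This proves (ii). $\square$

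## 5. PROOF OF THE MAIN THEOREM

Choose two disjoint one-holed tori in $S-\{*\}$, and in each of them two simple closed curves meeting once. For $e\ge2$, the $e$-th powers of the two twists in one torus act on its homology by the matrices
$$\begin{pmatrix}1&e\\0&1\end{pmatrix},\qquad\begin{pmatrix}1&0\\-e&1\end{pmatrix},$$
which generate a free group of rank two. So the $e$-th powers of the four twists generate a copy of $A$ in $\mathrm{Mod}(S,*)$, and this copy injects into $\mathrm{Mod}(S)$.

### 5.1. SURFACE BUNDLES

**Proof of theorem 3.2.** Put $h_0=m+4$ and $g_0=2^{2\ell+2}$. In the first case we use the copy of $A$ above, with $e=2$, and the test family of proposition 4.3.

In the second case write $g=2k$. Build $S$ from a sphere by adding $2k$ handles, arranged in two orbits of a rotation $\sigma$ of order $k$. Let $*$ be a pole. Place a copy of $A$ on one handle from each orbit, and move it round with $\sigma$. This defines a homomorphism $A^k\rtimes\langle\sigma\rangle\to\mathrm{Mod}(S,*)$. The resulting action on $H_1(S)$ is faithful, so the group injects into $\mathrm{Mod}(S)$. We use the test family of proposition 4.4.

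In both cases put $M=E(u^*)$ and $M_w=E(u^w)$. Properties (a) and (c) follow from conditions (i) and (iii) and lemma 2.3. Property (b′) follows from condition (ii) and lemma 2.4. $\square$

In the first case $u^*$ is Nielsen equivalent to the tuple consisting of the four squared twists and identity entries. This gives the description of $M$ in the introduction.

### 5.2. THE HYPERBOLIC CONSTRUCTION

**Proof of theorem 3.1.** Take $S$ and $\varphi$ from lemma 2.2. The class $\varphi$ is pseudo-Anosov, as its mapping torus is hyperbolic.

Koberda [16] considers finite collections of Dehn twists and pseudo-Anosov classes, no two of which generate a virtually cyclic group. He proves that all sufficiently high powers generate the right-angled Artin group in which two generators commute when their supports are disjoint. We can therefore fix $e\geq 2$ so that $\varphi^e$ and the $e$-th powers of our four twists generate the free product
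$$\langle\varphi^e\rangle*A\subset\mathrm{Mod}(S).$$

Let $Y\subset X$ be given by lemma 2.2 for this $e$. A collar $Y\times[0,1]$ is an $S$-bundle over an annulus. Let $S\times D$ be the part lying over a disc. With the test family of proposition 4.3, put
$$M=X(u^*),\qquad M_w=X(u^w).$$
Properties (a) and (c) follow from lemma 2.3.

Let $u$ be any of these tuples. The two boundary components of the collar cut $X(u)$ into two parts. One is $W$, the result of cutting $X$ along $Y$, which may be disconnected. The other is an $S$-bundle $Z(u)$ over a surface of genus $h$ with two boundary circles. Both copies of $Y$ are $\pi_1$-injective on both sides. So we can begin a hierarchy with them and complete it by lemmas 2.1 and 2.2. Thus $X(u)$ is Haken.

The group $\Lambda(u)=\pi_1Z(u)$ has the form $\Pi\rtimes U$, with $U$ free of rank $2h+1$. Its monodromy group is $\langle\varphi^e\rangle*\langle u\rangle$.

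**Claim 1.** *The group $\pi_1X(u)$ is hyperbolic relative to $\Lambda(u)$.*

Each component of $W$ is a compact hyperbolic manifold with totally geodesic boundary. Its boundary subgroups form a malnormal quasiconvex family, so its fundamental group is hyperbolic relative to them ([3], Theorem 7.11).

We now apply Dahmani's combination theorem ([6], Theorem 0.1). Amalgamating a peripheral subgroup with a finitely generated group that contains it preserves relative hyperbolicity, and the larger group replaces the peripheral subgroup. Relative hyperbolicity is also preserved by an amalgam or HNN extension that identifies one peripheral subgroup with a subgroup of another, and the first of the two is then dropped from the list. Attach $Z(u)$ along one copy of $Y$ and then along the other. The only peripheral subgroup left is $\Lambda(u)$, as claimed.

**Claim 2.** *The group $\Lambda(u)$ is not hyperbolic relative to any family of proper subgroups.*

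Suppose it were. The centraliser $C$ of $\Pi$ in $\Lambda(u)$ is normal. It is isomorphic to the kernel of the monodromy, which contains the meridians of $V$, so it is a non-abelian free group.

A non-trivial element of $\Pi$ has infinite order and commutes with $C$. Its centraliser is not virtually cyclic, so the element lies in a conjugate of a peripheral subgroup. By almost malnormality, that conjugate contains $C$. But a proper almost malnormal subgroup cannot contain an infinite normal subgroup. This proves the claim.

Behrstock, Druţu and Mosher ([2], Theorems 4.1 and 4.8; see also [8]) proved the following. Suppose two groups are hyperbolic relative to subgroups that are not themselves hyperbolic relative to proper subgroups. Then a quasi-isometry between the groups carries each peripheral coset to within finite Hausdorff distance of a peripheral coset, and so induces a quasi-isometry between peripheral subgroups.

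Assume that $\pi_1M_w$ is quasi-isometric to $\pi_1M$. By the two claims, $\Lambda(u^w)$ is quasi-isometric to $\Lambda(u^*)$. Lemma 2.5 now shows that $\mathbb Z*P_w$ is quasi-isometric to $\mathbb Z*A$. Finite presentability is a quasi-isometry invariant and passes to retracts. Hence $P_w$ is finitely presented, and condition (ii) gives $w=1$. This proves (b). $\square$

### 5.3. CONSEQUENCES

**Proof of theorem 1.1.** Consider an equivalence relation lying between diffeomorphism and quasi-isometry of fundamental groups. By theorem 3.1, $M_w$ is equivalent to $M$ exactly when $w=1$ in $K$, and this is undecidable. That settles $n=4$.

For $n>4$, take the bundles of theorem 3.2 and multiply them by the torus $T^{n-4}$. The products are Haken by lemma 2.1. The fundamental groups of the bundles have trivial centre, so they are rec
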